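\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm]{geometry}

\newtheorem{tma}{Theorem}[section]
\newtheorem{defn}{Definition}
\newtheorem{lema}{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dist}{dist}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\stp}[1]{\medskip\noindent\textbf{Step #1.}}

\title{The exact lifespan of Ricci flow on open three-dimensional spaces of nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be $\R^3$ with a complete metric of nonnegative Ricci curvature. We also allow singular metrics, such as metrics with cone points, that are noncollapsed limits of manifolds with this curvature condition. We prove that a smooth complete Ricci flow comes out of $X$ and lasts until
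$$T=\frac1{8\pi}\lim_{r\to\infty}\frac{\Vol B(p,r)}{r},$$
and that no complete flow with nonnegative Ricci curvature lasts longer. Thus a singularity forms if and only if the volume growth is linear. We assume neither an upper curvature bound nor a uniform lower bound on the volume of unit balls. The proof applies the Gauss--Bonnet theorem to surfaces of prescribed mean curvature.
\end{abstract}

\maketitle

\section{Introduction}
The lifespan of Ricci flow on a surface is determined by the area. A metric on the sphere flows for a time $\Area/8\pi$. G. Giesen and P. Topping \cite{GT} showed that any conformal metric on the plane has an instantaneously complete flow, which lasts for a time $\Area/4\pi$. Area plays the same role for singular initial data. Following Topping's contraction of cusps \cite{Top1}, D. Ramos \cite{Ra} smoothed out cone points by flowing truncated cones, whose areas provide a common existence time.

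In dimension three, under a lower Ricci bound, the existence times of R. Hochard \cite{Ho} and of M. Simon and Topping \cite{ST1}, \cite{ST2} depend on a lower bound for the volume of all unit balls. Without such a bound, a noncollapsed Ricci limit space can be flowed on a region of spacetime whose height tends to zero at infinity \cite{MT}. For smooth metrics of nonnegative \emph{sectional} curvature, E. Cabezas-Rivas and B. Wilking \cite{CRW} constructed complete flows. In dimension three they found the exact lifespan, which is given by the formula in the abstract when the soul is a point.

For nonnegative \emph{Ricci} curvature, Y. Lai \cite{Lai} constructed a smooth flow from any complete three-manifold. Her theorem does not determine the maximal time, or whether it is finite. It also leaves open whether the flow is complete, as conjectured by Topping \cite{Top2}; partial results on completeness are due to A. Chau and A. Martens \cite{CM}. We determine the maximal time, both for smooth and for singular initial data. The completeness of Lai's flow is proved along the way. Singular data are attained in the following sense.

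\begin{defn}\label{def1}
A Ricci flow $g(t)$, $t\in(0,T)$, on a manifold $M$ has the metric space $X$ as initial condition if the distances $d_{g(t)}$ converge locally uniformly, as $t\to0$, to a distance $d_0$ such that $(M,d_0)$ is isometric to $X$.
\end{defn}

The method of \cite{CRW} rests on convex exhaustions and on Petrunin's bound $\int_{B(x,r)}R\le Cr$. Neither is available here, and the second is now known to be false for nonnegative Ricci curvature \cite{HZ}, \cite{Xu}. We follow instead the area of surfaces of prescribed mean curvature, Gromov's $\mu$-bubbles \cite{Gr}. By stability and Gauss--Bonnet, such a surface loses area at the rate $4\pi\chi$, up to small errors. For minimal surfaces this computation is due to R. Hamilton \cite{Ham}; see also \cite{MN}.

We use it twice. Thin bubbles show that a ball $B(x,r)$, however collapsed, keeps its shape for a time proportional to $\Vol B(x,r)/r$. Large bubbles measure the coefficient of linear volume growth. To obtain the rate $8\pi$ we must show that the large bubbles are spheres rather than tori. We do so with double covers and the excess estimate of Abresch and Gromoll \cite{AG}, a combination that goes back to C. Sormani \cite{So3}. The argument is three-dimensional, and we do not address uniqueness of the flow.

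Sections \ref{secgrowth} and \ref{secflow} introduce the spaces and the flows, and contain the main theorems. Section \ref{secanchor} controls distances from well chosen points, and section \ref{secbubble} describes the bubbles. These are combined in section \ref{seckeep} to prove the local estimate. Section \ref{secspheres} identifies the large bubbles. Section \ref{secmax} shows that no flow outlives the time $T$, and section \ref{secexist} constructs one that reaches it.

\section{Volume growth}\label{secgrowth}
Manifolds are connected and three-dimensional, and $R$ is the scalar curvature. Inequalities for Laplacians of distance functions hold in the distributional and barrier senses. When we apply the divergence theorem to such functions, we approximate the indicator of the domain by Lipschitz functions.

On a complete manifold with $\Ric\ge0$ we put
$$a(x,r)=\frac{\Vol B(x,r)}{r}.$$
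This quantity scales like an area, and hence like time in the Ricci flow. Bishop--Gromov comparison gives $a(x,r)\le\frac{4\pi}3r^2$, as well as the Calabi--Yau inequality
\begin{equation}\label{CY}
a(x,r)\ge c\,a(x,r_0)\qquad\text{if $r\ge r_0$ and some point lies at distance $r$ from $x$,}
\end{equation}
with a universal $c>0$. If $\Sigma$ is a closed $C^2$ surface through $x$ with mean curvature $|H|\le H_0$, the Heintze--Karcher inequality gives
\begin{equation}\label{HK}
a(x,r)\le 2(1+H_0r)^2\Area(\Sigma).
\end{equation}

\begin{defn}
An \emph{open limit space} is a metric space $X$, homeomorphic to $\R^3$, which is the pointed Gromov--Hausdorff limit of complete orientable manifolds $(M_i,p_i)$ with $\Ric\ge0$ and $\inf_i\Vol B(p_i,1)>0$. Its \emph{asymptotic area} is
$$\A(X)=\limsup_{r\to\infty}\frac{\mathcal H^3(B(p,r))}{r}\in(0,\infty].$$
\end{defn}

Every complete metric on $\R^3$ with $\Ric\ge0$ is an example. So is the graph of any convex function on $\R^3$, with all its edges and cone points. The topological assumption selects the essential case: any other complete open manifold with $\Ric\ge0$ is covered by the product of a surface and a line \cite{SY}, \cite{Liu}, where the two-dimensional theory applies. We will see in section \ref{secmax} that the $\limsup$ is a limit. For smooth metrics this is part of the next lemma.

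\begin{lema}\label{lemend}
Let $M$ be complete, with one end and $\Ric\ge0$. Then $\A=\lim_{r\to\infty}a(p,r)$ exists in $(0,\infty]$. If it is finite, then:
\begin{enumerate}
\item[(a)] There is a ray $\gamma$ from $p$ with $\dist(x,\gamma)=o(d(p,x))$ as $x\to\infty$. The spaces $(M,d/\rho,dV/\rho,p)$ converge to $([0,\infty),\A\,dx,0)$ as $\rho\to\infty$.
\item[(b)] A compact $C^2$ domain containing $B(p,\rho)$ has boundary area at least $\A-o(1)$ as $\rho\to\infty$.
\end{enumerate}
\end{lema}

\begin{proof}
By \eqref{CY}, $a(p,r)$ either tends to infinity or stays bounded. In the second case Sormani \cite{So1}, \cite{So2} proved that the Busemann function $b$ of a ray has compact level sets, and that $\{b=r\}$ has diameter $o(r)$. As $M$ has one end, the sublevel sets are compact too, and $b/d(p,\cdot)\to1$.

We have $\Delta b\ge0$. Apply the divergence theorem to $\psi(b)\nabla b$ with $\psi$ piecewise linear. It shows that $\Vol\{r<b<r+1\}$ is nondecreasing in $r$, and that it is at most the boundary area of any compact domain containing $\{b\le r+1\}$. The limit of this volume is $\A$, and all the claims follow.
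\end{proof}

We also need one fact about collapsed limits \cite{CC}, \cite[Theorem 4.1]{AHT}. Let $(X,d,\m)$ be a pointed measured limit of complete manifolds with $\Ric\ge0$ and normalized volumes, and assume it is not a point. Then $\m$-almost every $x$ is \emph{regular}. This means that for some $k\in\{1,2,3\}$ the normalized blow-ups at $x$ converge to $\R^k$ with a multiple of Lebesgue measure, and $\m(B(x,r))/r^k$ has a finite positive limit as $r\to0$.

\section{Ricci flow on open three-manifolds}\label{secflow}
When a cusp contracts, a new point enters the manifold from infinity. We cannot exclude this in advance, so we work with Ricci flow spacetimes. Such a spacetime $\M$ has time slices $(\M_t,g(t))$ and a time vector field, whose integral curves are the \emph{worldlines}, along which $\partial_tg=-2\Ric$. The slices need not be diffeomorphic to each other. We write $d_t$, $B_t$, $\Vol_t$, $dV_t$ and $a_t$ for the objects defined by $g(t)$.

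\begin{defn}
A Ricci flow spacetime over $[0,T)$ is \emph{admissible} if its slices are connected and complete with $\Ric\ge0$, and some worldline $p$ is defined on all of $[0,T)$.
\end{defn}

A closed ball of one slice is compact, so it flows smoothly for nearby times. Hence the sets
\begin{equation}\label{compact}
\{(x,t):t\le T',\ d_t(p,x)\le L\},\qquad T'<T,
\end{equation}
are compact. Lengths do not increase, so every worldline continues forward up to $T$. We therefore regard $\M_s$ as an open subset of $\M_t$ for $s\le t$, with
$$d_t\le d_s,\qquad dV_t\le dV_s,\qquad \partial_t\,dV_t=-R\,dV_t.$$
Followed backward, a worldline either reaches time $0$ or has $d_t(p,\cdot)\to\infty$.

We rely on two published results.
\begin{itemize}
\item (Lai \cite[Theorem 1.3, the remark after it, and Section 8]{Lai}.) Every complete orientable manifold $M$ with $\Ric\ge0$ is the initial slice of an admissible flow on some $[0,T)$. If $T<\infty$, then $\limsup_{t\to T}|\Rm|(x,t)=\infty$ for every $x\in M$. We call this \emph{Lai's flow}.
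\item (Simon--Topping \cite[Lemma 2.1]{ST1}.) For each $v>0$ there are $C,\hat T>0$ with the following property. If a complete Ricci flow with $\Ric\ge0$ has $\Vol_sB_s(x,1)\ge v$ for all $s\in[0,t]$, where $t\le\hat T$, then $|\Rm|(x,t)\le C/t$.
\end{itemize}

Our main results are the following.

\begin{tma}\label{tmaexist}
Let $X$ be an open limit space and let $T=\A(X)/8\pi\in(0,\infty]$. There is a smooth complete Ricci flow $g(t)$, $t\in(0,T)$, with $\Ric\ge0$ and initial condition $X$. If $T<\infty$, its curvature is unbounded at every point as $t\to T$. If $X$ is a Riemannian manifold, the flow can be taken smooth on $[0,T)$.
\end{tma}

\begin{tma}\label{tmamax}
Let $g(t)$, $t\in(0,T')$, be any complete Ricci flow with $\Ric\ge0$ whose initial condition is an open limit space $X$. Then
$$\A(g(t))=\A(X)-8\pi t\qquad\text{for all }t\in(0,T').$$
In particular $T'\le\A(X)/8\pi$.
\end{tma}

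For complete flows that are smooth at $t=0$, the condition $\Ric\ge0$ is automatically preserved \cite{CXZ}. Both theorems depend on an estimate in which no constant depends on the amount of collapsing.

\begin{tma}\label{tmalocal}
For each $\eta\in(0,1)$ there is $\tau(\eta)>0$ such that the following holds in every admissible flow. If $x\in\M_s$, $r>0$ and $0\le t-s\le\tau(\eta)\,a_s(x,r)$, then
$$\Vol_t(B_s(x,r))\ge(1-\eta)\Vol_s(B_s(x,r))\qquad\text{and}\qquad d_t\ge d_s-\eta r\ \text{ on }B_s(x,r).$$
\end{tma}

The shrinking cylinder $S^2\times\R$ shows that this time scale is optimal, at every radius.

\section{Anchoring distances}\label{secanchor}
Where curvature is large, distances can shrink very quickly. On average they cannot.

\begin{lema}\label{lemmean}
In an admissible flow, every $g(s)$-ball $B$ satisfies
$$\int_B\int_B|\partial_s\,d_s(x,y)^2|\,dV_s\,dV_s\le C\,\Vol_s(B)^2.$$
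\end{lema}

\begin{proof}
Fix $s$. Let $\gamma$ be the minimizing geodesic from $x$ to a point $y$ outside the cut locus, and let $d$ be its length. Along $\gamma$, the Riccati inequality for $m=\Delta d(x,\cdot)$ gives $(\sigma^2m)'\le2-\sigma^2\Ric(\gamma',\gamma')$. Hence
$$I(x,y):=\frac1d\int_0^d\sigma^2\Ric(\gamma',\gamma')\,d\sigma\le3-\tfrac12\Delta_yd^2.$$
The singular part of $\Delta d^2$ is nonpositive. Integrating against a Lipschitz cutoff supported in the doubled ball, we obtain $\int_BI(x,y)\,dV(y)\le C\Vol(B)$ for $x\in B$. Finally,
$$|\partial_sd^2|=2d\int_0^d\Ric(\gamma',\gamma')\,d\sigma\le4I(x,y)+4I(y,x).\qedhere$$
\end{proof}

Consider now admissible flows $\M^i$, points $z_i\in\M^i_0$ and times $t_i\to0$. Put $v_i=\Vol_0B_0(z_i,1)$. After passing to a subsequence,
$$(\M^i_0,d_0,dV_0/v_i,z_i)\to(X,d,\m,z),\qquad dV_{t_i}/v_i\rightharpoonup\theta\,\m,$$
where $dV_{t_i}$ is restricted to $\M_0^i$ and $0\le\theta\le1$. We call this a \emph{convergent sequence}. The function $\theta$ is the fraction of volume that survives. We denote by $U$ the support of $\theta\m$. In the rest of this section we assume $U\neq\emptyset$, and constants may depend on the sequence but not on $i$ or on $s\in[0,t_i]$.

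A convergent sequence of points $q_i\in\M_0^i$ is an \emph{anchor} if, for every $L$,
$$\int_0^{t_i}\int_{B_s(q_i,L)}|\partial_s\,d_s(q_i,\cdot)^2|\,dV_s\,ds=o(v_i).$$

\begin{lema}\label{lemanchor}
\emph{(a)} For large $i$, $x\in B_s(z_i,L)$ and $r\le L$ we have $C_L^{-1}r^3v_i\le\Vol_sB_s(x,r)\le C_Lv_i$.

\emph{(b)} Every point of $U$ is the limit of an anchor.
\end{lema}

\begin{proof}
Let $x_i$ converge to a point of $U$, let $0<\delta\le1$, and put $Q_i=B_0(x_i,\delta)$. Then $\Vol_{t_i}(Q_i)\ge cv_i$. Since $Q_i\subset B_s(x_i,1)$, the volume $\omega(s)=\Vol_sB_s(x_i,1)$ is at least $cv_i$. For an upper bound, define
$$G(s)=\int_{Q_i}\int_{\M_s}(9-d_s(x,y)^2)_+\,dV_s(x)\,dV_{t_i}(y).$$
We have $G(0)\le Cv_i^2$ and $G\ge cv_i\omega$. Lemma \ref{lemmean}, volume doubling and $dV_{t_i}\le dV_s$ give $G'\le C\omega^2\le CG^2/v_i^2$. Since $t_i\to0$, it follows that $G\le Cv_i^2$, and so $\omega\le Cv_i$. Bishop--Gromov comparison now gives (a).

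By (a) and Lemma \ref{lemmean},
$$\int_{Q_i}\int_0^{t_i}\int_{B_s(y,L)}|\partial_sd_s(y,\cdot)^2|\,dV_s\,ds\,dV_{t_i}(y)\le C_Lt_iv_i^2.$$
So for some $y\in Q_i$ the inner double integral is at most $C_{L,\delta}\,t_iv_i$. Letting $L\to\infty$ and $\delta\to0$ slowly gives (b).
\end{proof}

We drop the index $i$ from anchors. A \emph{test function} is a function
$$\Phi_s=\phi\big(d_s(q^1,\cdot)^2,\dots,d_s(q^n,\cdot)^2\big),$$
where the $q^j$ are anchors and $\phi\ge0$ is a fixed Lipschitz function with compact support. We set $\Phi_0=0$ outside $\M_0$.

\begin{lema}\label{lemtest}
The following hold, uniformly in $s$.
\begin{enumerate}
\item[(a)] Every test function satisfies
\begin{gather*}
\int_0^{t_i}\!\!\int|\partial_s\Phi_s|\,dV_s\,ds=o(v_i),\qquad\int|\Phi_s-\Phi_0|\,dV_s=o(v_i),\\
\int_0^{t_i}\!\!\int R\,\Phi_s\,dV_s\,ds\le\int\Phi_0\,dV_0+o(v_i).
\end{gather*}
\item[(b)] Let $q$ be an anchor and $L,\epsilon>0$. Apart from a set of $g(s)$-volume $o(v_i)$, the points of $B_s(q,L)$ belong to $\M_0$ and satisfy $d_0(q,\cdot)\le d_s(q,\cdot)+\epsilon$.
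\item[(c)] If $x_i\to x\in U$ and $x_i'\to x'\in U$, then $d_s(x_i,x_i')\to d(x,x')$.
\item[(d)] Any two points of $U$ have a midpoint in $U$.
\end{enumerate}
\end{lema}

\begin{proof}
The first estimate in (a) follows from the definition of an anchor. For the second, integrate $\partial_s\Phi$ along worldlines and use that the volume form decreases. On a worldline that comes from infinity, $\Phi$ vanishes at first, so it causes no error. For the third, differentiate $\int\Phi_s\,dV_s$. Part (b) is the second estimate for $\Phi_s=((L+1)^2-d_s(q,\cdot)^2)_+$.

In (c) we may assume that $x_i$ is an anchor, because $d_s\le d_0$. The ball $B_0(x_i',\epsilon)$ has $g(s)$-volume at least $c_\epsilon v_i$. By (b) it contains a point whose distance from $x_i$ has dropped by at most $\epsilon$. This proves (c).

For (d), take anchors converging to $x,x'\in U$, and let $y_i$ be a $g(t_i)$-midpoint of them. The ball $B_{t_i}(y_i,\epsilon)$ has volume at least $c_\epsilon v_i$. By (b), most of its points are within $d_0$-distance $\frac12d(x,x')+3\epsilon$ of both anchors. So the closed set $U$ contains approximate midpoints, and therefore a midpoint.
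\end{proof}

\section{Trapping bubbles}\label{secbubble}
On a complete manifold with $\Ric\ge0$, let $f$ be a $1$-Lipschitz function that equals a negative constant outside a compact set, and let $h=\Lambda f$ with $\Lambda>0$. For a set $\Omega$ of locally finite perimeter put
$$E(\Omega)=\Per(\Omega)+\int_{D(\Omega)}|h|\,dV,\qquad D(\Omega)=\Omega\,\triangle\,\{h>0\}.$$
For bounded $\Omega$ this is $\Per(\Omega)-\int_\Omega h+\int h_+$. By lower semicontinuity, $E$ attains its minimum $F$. We call a minimizer a \emph{bubble}. By the standard regularity theory, its boundary $\Sigma$ is an embedded $C^2$ surface, with mean curvature $H=h$ for the outer normal $\nu$.

\begin{lema}\label{lembubble}
\begin{enumerate}
\item[(a)] If $h>3/\rho$ on $\overline B(q,\rho)$, then $B(q,\rho)\subset\Omega$. If $h<-3/\rho$ there, then $B(q,\rho)\cap\Omega=\emptyset$. In particular $\Omega$ is bounded and $\Sigma$ is closed.
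\item[(b)] $\displaystyle-\int_\Sigma h^2\le\int_\Sigma(R-\Ric(\nu,\nu))-4\pi\chi(\Sigma)\le\Lambda\Area(\Sigma)$.
\item[(c)] $F\le\big(\frac1{2\delta}+\Lambda\delta\big)\Vol\{|f|\le\delta\}$ for every $\delta>0$.
\end{enumerate}
\end{lema}

\begin{proof}
(a) We have $\Delta\, d(q,\cdot)^2\le6$. For almost every $r$, the divergence theorem on $B\setminus\Omega$, where $B=B(q,r)$, gives
$$\Area(\partial B\setminus\Omega)\le\Area(\Sigma\cap B)+\tfrac3r\Vol(B\setminus\Omega).$$
Thus $E(\Omega\cup B)-E(\Omega)\le\int_{B\setminus\Omega}(3/r-h)$. For $r$ close to $\rho$ this is negative unless $B\setminus\Omega$ is null. The other case follows by taking complements.

(b) Let $\mathrm{II}$ be the second fundamental form. The outer parallel surface at distance $\epsilon$ has mean curvature $H-\epsilon(\Ric(\nu,\nu)+|\mathrm{II}|^2)+o(\epsilon)$, while $h$ drops by at most $\Lambda\epsilon$. Minimality therefore gives
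$$0\le\int_\Sigma(\Ric(\nu,\nu)+|\mathrm{II}|^2)\le\Lambda\Area(\Sigma).$$
Now integrate the Gauss equation $R-\Ric(\nu,\nu)=2K_\Sigma+\Ric(\nu,\nu)+|\mathrm{II}|^2-H^2$.

(c) Average $E(\{f>c\})$ over $c\in(-\delta,\delta)$ and use the coarea formula.
\end{proof}

Now let $h_s$ be a family of such functions on the slices of an admissible flow. Assume that $h_s$ is locally Lipschitz in spacetime, and equal to a fixed negative constant outside $B_s(p,L)$ for some $L$. Let $E_s$ and $F(s)$ be the corresponding energy and minimum.

\begin{lema}\label{lemder}
The function $F$ is locally Lipschitz. For almost every $s$ and every bubble $\Omega_s$,
$$\Big|F'(s)+\int_{\Sigma_s}(R-\Ric(\nu,\nu))\Big|\le\int_{D(\Omega_s)}R\,|h_s|\,dV_s+\int|\partial_sh_s|\,dV_s.$$
\end{lema}

\begin{proof}
By Lemma \ref{lembubble}(a), all bubbles lie in a set of the form \eqref{compact}, locally in time. This gives the Lipschitz bound. The function $s'\mapsto E_{s'}(\Omega_s)$ touches $F$ from above at $s$, so the two derivatives agree for almost every $s$. It remains to differentiate $\Area(\Sigma_s)-\int_{\Omega_s}h+\int h_+$, using $\partial_s\,dA=-(R-\Ric(\nu,\nu))\,dA$ and $\partial_s\,dV=-R\,dV$.
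\end{proof}

\section{Keeping volume}\label{seckeep}
We first treat convergent sequences whose limit is Euclidean. The idea is to place a thin bubble, shaped like a coin, across the region where volume is lost. Write $x=(x_1,x')\in\R^k$. The two faces of the coin will be near the set
$$Z_w=\{x:\ \big||x_1|-w\big|\le w^2,\ |x'|\le1\}.$$

\begin{lema}\label{lemcoin}
There is a universal constant $C$ such that for each $w\in(0,10^{-3})$ there is an $L$ with the following property. Suppose a convergent sequence has $t_i/v_i\to0$, that its limit is $(\R^k,0)$ with a multiple of Lebesgue measure, and that $0,\pm Le_1\in U$. Then the mean $\bar\theta$ of $\theta$ over $Z_w$ is at least $1-Cw$.
\end{lema}

\begin{proof}
Take anchors $y\to0$ and $q_\pm\to\pm Le_1$, and define
\begin{gather*}
r_s=d_s(y,\cdot),\qquad b_s=\tfrac12\big(d_s(q_-,\cdot)-d_s(q_+,\cdot)\big),\\
f_s=\max\{\min\{w-|b_s|,\,1-r_s\},\,-w\},\qquad h_s=w^{-3}f_s.
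\end{gather*}
The function $f_s$ is $1$-Lipschitz for $g(s)$. Moreover $f_s+w$ is a test function, since it does not depend on $r_s$ near $y$ and its support is far from $q_\pm$. In this proof $C$ is universal. We write $\Psi$ for errors whose $\limsup$ as $i\to\infty$ is at most $C(w)/L$. For instance, on bounded sets $b_0$ converges to $x_1$ up to an error $\Psi$. Let $P$ be such that $\m(Z_w)=4w^2P$; it depends only on $k$.

\stp{1} \emph{For every $s$, the set $D(\Omega_s)$ is contained in}
\begin{equation}\label{layer}
\{|f_s|\le15w^2\}\cup\{|f_s|\le4w^{3/2},\ r_s\ge1-2w\}.
\end{equation}
Lemma \ref{lembubble}(a), for balls of radius $2w^{3/2}$, shows that $|f_s|\le4w^{3/2}$ on $D(\Omega_s)\cup\Sigma_s$.

To improve this, note that by Lemmas \ref{lemanchor}(a) and \ref{lemtest}(b) every point of $B_s(y,3)$ is at $g(s)$-distance $o(1)$ from $B_0(y,4)$. Since $d_s\le d_0$ and $d_s(q_-,q_+)\to2L$, we obtain
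$$d_s(q_-,\cdot)+d_s(q_+,\cdot)-d_s(q_-,q_+)\le\Psi\qquad\text{on }B_s(y,3).$$
Thus moving a distance $w/4$ toward $q_\pm$ changes $b_s$ by $\pm w/4$, up to $\Psi$.

Let $x$ satisfy $r_s(x)\le1-2w$ and $15w^2\le|f_s(x)|\le4w^{3/2}$. By symmetry assume $b_s(x)>0$. On $B_s(x,w)$ we have $f_s=\max\{w-|b_s|,-w\}$. Move from $x$ a distance $w/4$ to a point $q$, toward $q_-$ if $f_s(x)>0$ and toward $q_+$ otherwise. The ball $B_s(q,w/4+w^2)$ contains $x$. On its closure $f_s$ has the sign of $f_s(x)$, and $|f_s|\ge13w^2$, so $|h_s|\ge13/w$. By Lemma \ref{lembubble}(a), $x\notin D(\Omega_s)$.

\stp{2} \emph{We have $F(t_i)\ge F(0)-(Cw+\Psi)v_i$.}
On the first set in \eqref{layer} we have $|h_s|\le15/w$, and the corresponding subset of $\R^k$ has measure at most $Cw^2+\Psi$. On the second we have $|h_s|\le4w^{-3/2}$, and the corresponding measure is at most $Cw^{5/2}+\Psi$. So on $D(\Omega_s)$ the function $|h_s|$ is bounded by a test function $\Phi_s$ with $\int\Phi_0\,dV_0\le(Cw+\Psi)v_i$. By Lemma \ref{lemtest}(a), the right side of Lemma \ref{lemder} has time integral at most $(Cw+\Psi)v_i$.

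The empty set as a competitor gives $\Area(\Sigma_s)\le C_1v_i$, with $C_1$ independent of $i$ and $s$. By \eqref{HK} and Lemma \ref{lemanchor}(a), each component of $\Sigma_s$ has area at least $c_1v_i$. So $\chi(\Sigma_s)$ is bounded above. By Lemma \ref{lembubble}(b), the surface term in Lemma \ref{lemder} has time integral $O(t_i)=o(v_i)$.

\stp{3} \emph{We have $F(0)\ge(2P-Cw-\Psi)v_i$.}
By Step 1,
$$\{|b_0|\le w/2,\ r_0\le1-w\}\subset\Omega_0\subset B_0(y,2).$$
Let $u_\pm=d_0(q_\pm,\cdot)$. Let $\psi$ equal $1$ up to $L-w/3$, equal $0$ from $L-w/4$ on, and be linear in between. Since $\Delta u_\pm\le3/L$ on $\Omega_0$, the divergence theorem for $\psi(u_\pm)\nabla u_\pm$ gives
$$\int_{\Sigma_0}\psi(u_\pm)\ge\int_{\Omega_0}|\psi'(u_\pm)|\,dV_0-\frac3L\Vol_0(\Omega_0)\ge(P-Cw-\Psi)v_i.$$
The functions $\psi(u_+)$ and $\psi(u_-)$ have disjoint supports, so we may add the two inequalities.

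\stp{4} \emph{We have $F(t_i)\le(2P\bar\theta+Cw+\Psi)v_i$.}
In $\R^k$, the set corresponding to $\{|f|\le w^2\}$ lies in $Z_w$, apart from measure $Cw^3+\Psi$. Approximate its indicator from above by test functions and use Lemma \ref{lemtest}(a). This gives
$$\Vol_{t_i}\{|f_{t_i}|\le w^2\}\le(4w^2P\bar\theta+Cw^3+\Psi)v_i.$$
Now apply Lemma \ref{lembubble}(c) with $\delta=w^2$.

\medskip
Steps 2, 3 and 4 prove the lemma when $L$ is large in terms of $w$.
\end{proof}

\begin{lema}\label{lemdich}
Suppose a convergent sequence has $t_i/v_i\to0$, and its limit is $\R^k$ with a multiple of Lebesgue measure. Then $U$ is convex and $\theta$ is its indicator function. If $k\ge2$, then $U$ is empty or all of $\R^k$.
\end{lema}

\begin{proof}
Assume $U\ne\emptyset$. It is convex by Lemma \ref{lemtest}(d), and it has positive measure. Fixed rescalings and changes of base point preserve the hypotheses. Applying Lemma \ref{lemcoin} at small scales around a Lebesgue point $x$ of $\theta$ in the interior of $U$, we get $\theta(x)\ge1-Cw$ for every $w$. So $\theta$ is the indicator of $U$.

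Suppose $k\ge2$ and $U\ne\R^k$, and take a boundary point with a unique supporting hyperplane. After a rigid motion and a large dilation, $U$ lies in $\{x_k\ge0\}$ and contains $we_k$ and $we_k\pm Le_1$. The mean of $\theta$ over $we_k+Z_w$ is then at most $\frac12+Cw$. For small $w$ this contradicts Lemma \ref{lemcoin}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmalocal}]
Suppose the volume estimate fails for some $\eta$. Then there are $\tau_i\to0$ and admissible flows containing \emph{bad} quadruples $(x,r,s,t)$. By this we mean that $0\le t-s\le\tau_ia_s(x,r)$ and that $B_s(x,r)$ loses more than a fraction $\eta$ of its volume by time $t$.

In each flow we can choose the bad quadruple so that
\begin{equation}\label{pick}
\text{no }(x',r',s',t')\text{ with }r'\le r/2,\ s\le s'\le t'\le t,\ d_{s'}(x,x')\le2r\text{ is bad.}
\end{equation}
Otherwise we would obtain bad quadruples with radii tending to zero inside a compact set \eqref{compact}. That is impossible, because $R$ is bounded there and the lengths of the time intervals tend to zero.

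Normalize $s=0$ and $r=1$, and take $z_i=x$. We get a convergent sequence with $t_i\le\tau_iv_i$, for which the mean of $\theta$ over $B(z,1)$ is at most $1-\eta$. The limit is not a point, since otherwise $(x,\frac12,0,t)$ would be bad as well.

Choose a regular point $x_\infty\in B(z,1)$ which is a Lebesgue point of $\theta$ with $\theta(x_\infty)<1$. Blowing up at $x_\infty$ along a diagonal subsequence, we obtain a new convergent sequence, for which we keep the same notation. It has $t_i/v_i\to0$, its limit is $\R^k$, and $\theta$ is a constant smaller than $1$.

\emph{Case $k\ge2$.} Replace $t_i$ by an earlier time, at which the unit ball has lost a fixed fraction of its volume strictly between $0$ and $1$. The new $\theta$ is neither identically $0$ nor identically $1$. This contradicts Lemma \ref{lemdich}.

\emph{Case $k=1$.} The one-dimensional density at $x_\infty$ is positive, so the new sequence satisfies $t_i\le J\tau_iv_i$ for a fixed integer $J$. By \eqref{pick}, for large $i$ it contains no bad quadruple of radius $1$ at bounded distance from the base point. Divide $[0,t_i]$ into $2J$ equal parts, with endpoints $s_j$. Let $\theta_j$ and $U_j$ be the limits associated with the times $s_j$. We show by induction that $\theta_j\equiv1$.

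Suppose $\theta_j\equiv1$, and let $y$ be an anchor for $[0,s_j]$ converging to an arbitrary point of $\R$. Then $a_{s_j}(y,1)\ge v_i/2$. Since $(y,1,s_j,s_{j+1})$ is not bad, $B_{s_j}(y,1)$ has volume at least $(1-\eta)v_i/2$ at time $s_{j+1}$. By Lemma \ref{lemtest}(b), this ball lies in $B_0(y,2)$ apart from volume $o(v_i)$. So $U_{j+1}$ meets every closed interval of length $4$. Lemma \ref{lemdich} gives $U_{j+1}=\R$ and $\theta_{j+1}\equiv1$. At $j=2J$ this is a contradiction.

This proves the volume estimate. If the distance estimate failed, normalized counterexamples would give a convergent sequence with $t_i/v_i\to0$. The volume estimate applies to balls of any fixed radius in this sequence, so $U=X$. Lemma \ref{lemtest}(c) then gives a contradiction.
\end{proof}

We record a consequence. Let $\eta\le\frac14$ and $0\le t-s\le\frac12\tau(\eta)a_s(x,r)$, and apply the theorem to $B_s(x,2r)$. A path in $\M_t$ from $x$ that leaves $B_s(x,(1+2\eta)r)$ meets the boundary of that ball, so its $g(t)$-length is at least $r$. Therefore
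\begin{equation}\label{balls}
\begin{gathered}
B_s(x,r)\subset B_t(x,r)\subset B_s(x,(1+2\eta)r),\\
(1-\eta)\Vol_sB_s(x,r)\le\Vol_tB_t(x,r)\le\Vol_sB_s(x,(1+2\eta)r).
\end{gathered}
\end{equation}

\section{Spheres at infinity}\label{secspheres}
In this section the metric is fixed. Since the manifold may collapse at infinity, the topology of a large bubble cannot be read from a Gromov--Hausdorff limit. We detect it with covering spaces. Put $\lambda=10^{-6}$ and $\beta=\lambda^2$.

\begin{lema}\label{lemcover}
Let $M$ be complete with $\Ric\ge0$, let $\Omega$ be a compact $C^2$ domain, and put $W=M\setminus\Omega$ and $u=\dist(\cdot,\Omega)$. Assume that
\begin{equation}\label{ext}
\text{for each $x\in W$ there is $x'$ with }u(x')=3u(x)\text{ and }d(x,x')\le(2+\beta)u(x).
\end{equation}
Then a double cover of $W$ which is trivial over some set $\{u>r\}$ is trivial.
\end{lema}

\begin{proof}
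For small $r$, the inclusion $\{u>r\}\subset W$ is a homotopy equivalence. So it suffices to pass from $\{u>r\}$ to $\{u>(1-\lambda)r\}$. Normalize $r=1$, and lift $u$ and the metric to the cover. Let $S_+$ and $S_-$ be the sheets over $\{u>1\}$. On $\{u\le2\}$ define
$$e_\pm=\dist(\cdot,S_\pm\cap\{u\ge2\})+u-2\ge0,$$
using the length metric of the cover. These functions are $2$-Lipschitz and are exchanged by the deck transformation. They have three properties.
\begin{enumerate}
\item[(i)] We have $\min\{e_+,e_-\}\le2\beta$ on $\{0.9\le u\le2\}$. Indeed, the geodesic given by \eqref{ext} stays in $W$, and we follow its lift until it reaches $\{u=2\}$.
\item[(ii)] We have $e_\mp\ge2(u-1)$ on $S_\pm$, since a path between the sheets descends to $\{u=1\}$.
\item[(iii)] We have $\Delta e_\pm\le8$ where $0.9<u<1.1$ and $e_\pm<\frac12$. Indeed, minimizing paths from such points stay in $\{u\ge\frac12\}$, so Laplacian comparison applies to both terms.
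\end{enumerate}

Suppose $e_+\ne e_-$ throughout $\{1-\lambda<u<2\}$. Then the sign of $e_--e_+$ trivializes the cover there. By (i) and (ii) it agrees with the given trivialization on $\{\frac32<u<2\}$, and we are done.

Otherwise $e_+(x)=e_-(x)\le2\beta$ at a point with $1-\lambda<u(x)\le1+\beta$. Move from $x$ a distance $3\lambda$ along a path realizing $e_+$, to a point $x_1$. Then $e_+(x_1)\le2\beta$ and $u(x_1)\ge1+\lambda$. By (ii), $x_1\in S_+$ and $e_-(x_1)\ge2\lambda$.

We contradict this with the barrier of \cite{AG}. Let $\sigma=\dist(x_1,\cdot)$, $\sigma_0=6\lambda$, and
$$G=\tfrac32\sigma^2+3\sigma_0^3/\sigma-\tfrac92\sigma_0^2.$$
On $\{0<\sigma<\sigma_0\}$ we have $\Delta G\ge9$, so by (iii) $e_--G$ has no local minimum there. It is nonnegative on $\{\sigma=\sigma_0\}$ and negative at $x$. Hence it is negative somewhere on $\{\sigma=\lambda^{3/2}\}$. This gives $e_-(x_1)\le650\lambda^{3/2}<2\lambda$.
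\end{proof}

\begin{lema}\label{lemsphere}
Let $g$ be a complete metric on $\R^3$ with $\Ric\ge0$ and $\A<\infty$, and fix $K\ge100$. Let $\rho\to\infty$, take points $y$ with $d(p,y)=o(\rho)$, and let $\Omega$ be a bubble for
\begin{equation}\label{bigh}
h=K\rho^{-2}\max\{\min\{\rho-d(y,\cdot),\,\rho/2\},\,-\rho/2\}.
\end{equation}
Then $F\to\A$, and for large $\rho$:
\begin{enumerate}
\item[(a)] $|d(y,\cdot)-\rho|\le5\rho/K$ and $|h|\le5/\rho$ on $D(\Omega)\cup\Sigma$;
\item[(b)] $\Sigma$ is a single sphere.
\end{enumerate}
The size of $\rho$ needed in \emph{(a)} depends only on $K$ and on how close $(B(y,9\rho),d/\rho,y)$ is to $([0,9),0)$.
\end{lema}

\begin{proof}
Apply Lemma \ref{lembubble}(a) to the balls of radius $(1-4/K)\rho$ centered at $y$ and at a point $q$ with $d(y,q)=2\rho$. By Lemma \ref{lemend}(a), the second ball contains all points with $(1+5/K)\rho\le d(y,\cdot)\le2\rho$. For farther points use balls of radius $\rho/2$. This proves (a).

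Lemma \ref{lembubble}(c) with $\delta=\epsilon\rho$, for arbitrarily small $\epsilon$, gives $\limsup F\le\A$. Some component of $\Sigma$ encloses $B(y,\rho/2)$, and by Lemma \ref{lemend}(b) its area is at least $\A-o(1)$. By \eqref{HK}, any other component would have area at least $c\A$. So $F\to\A$, and both $\Sigma$ and $\Omega$ are connected for large $\rho$.

We next verify \eqref{ext} for the closure of $\Omega$. Fix a small $\delta>0$, depending only on $K$, and let $r=u(x)$. Suppose first that $r\ge\delta\rho$. Since $\Omega$ is connected, Lemma \ref{lemend}(a) shows that
$$u=d(p,\cdot)-\max_{\overline\Omega} d(p,\cdot)+o(\rho+u)\qquad\text{on }\{u\ge\delta\rho\}.$$
So we may take $x'$ on the ray $\gamma$.

Suppose now that $r<\delta\rho$. For $\xi\in\Sigma$ let $\ell(\xi)$ be the cut distance along the outer normal geodesic. Let $J(\xi,\sigma)$ be the Jacobian of the normal exponential map, set equal to $0$ for $\sigma\ge\ell(\xi)$. Since $\Ric\ge0$, we have $\partial_\sigma J\le H(\xi)J$. For $\sigma\le5\delta\rho$ it follows that $J\le2$ and
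$$\mu(\xi):=1+H(\xi)\int_0^\sigma J\,d\sigma'-J(\xi,\sigma)\ge0.$$
Moreover $\mu(\xi)\ge\frac12$ when $\ell(\xi)\le\sigma$, because $|H|\sigma\le25\delta$.

Compare $\Omega$ with $\{u\le\sigma\}$. Along the normal geodesic we have $h\ge H(\xi)-K\rho^{-2}\sigma$. So for almost every such $\sigma$,
$$0\le E(\{u\le\sigma\})-E(\Omega)\le\int_\Sigma\big(2K\rho^{-2}\sigma^2-\mu\big).$$
It follows that $\Area\{\ell\le4r\}\le CK\rho^{-2}r^2\A$. Hence the points of $\{0<u<2r\}$ whose normal geodesic stops minimizing by length $4r$ fill a volume of at most $CK\rho^{-2}r^3\A$. On the other hand, Bishop--Gromov comparison and Lemma \ref{lemend}(a) give
$$\Vol B(x,\beta r/2)\ge\Big(\frac{\beta r}{2\delta\rho}\Big)^3\Vol B(x,\delta\rho)\ge\frac{\beta^3}{8\delta^2}\,\rho^{-2}r^3\A.$$
If $\delta$ is small, this ball therefore meets a normal geodesic that minimizes up to length $4r$. The point $x'$ of that geodesic with $u(x')=3r$ satisfies \eqref{ext}.

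The complement of a large round ball in $\R^3$ is simply connected. So every double cover of $W=\R^3\setminus\overline\Omega$ is trivial over some $\{u>r\}$, and Lemma \ref{lemcover} gives $H^1(W;\mathbb Z_2)=0$. By Alexander duality and the Mayer--Vietoris sequence, the dimension of this group is the genus of $\Sigma$. This proves (b).
\end{proof}

\section{Maximality}\label{secmax}
\begin{proof}[Proof of Theorem \ref{tmamax}]
Since $d_t\le d_0$ and $d_0$ is continuous, the manifold carrying the flow is homeomorphic, hence diffeomorphic, to $\R^3$. Write $\A(t)=\A(g(t))$. In the first two steps we shift time, and assume that the flow is smooth at $t=0$.

\stp{1} \emph{If $\A(0)<\infty$ and $t\le\frac12\tau(\frac12)\A(0)$, then $\A(t)=\A(0)-8\pi t$.}

Take $\rho=\rho_i\to\infty$ and rescale the flow parabolically by $\rho^{-2}$. This gives a convergent sequence with $t_i=t\rho^{-2}$, $v_i\sim\A(0)\rho^{-2}$ and limit $[0,\infty)$. A ball $B_0(x,\epsilon\rho)$ with $d_0(p,x)=O(\rho)$ has $a_0(x,\epsilon\rho)\ge\A(0)-o(1)$. By Theorem \ref{tmalocal} it keeps half of its volume, so $U=[0,\infty)$.

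By Lemma \ref{lemtest}(c), uniformly in $s\le t$,
\begin{equation}\label{ray}
d_s=d_0+o(\rho)\qquad\text{on }B_0(p,10\rho).
\end{equation}
Thus the balls $(B_s(p,9\rho),d_s/\rho)$ are uniformly close to an interval, and $\A(s)\le\A(0)$.

Choose an anchor $y$ converging to $0$, fix $K\ge100$, and define $h_s$ by \eqref{bigh} with the distance $d_s$. Lemma \ref{lemsphere}(a) holds uniformly in $s$. In the original scale, Lemma \ref{lemtest}(a) therefore gives
$$\int_0^t\!\!\int|\partial_sh_s|\,dV_s\,ds=o(1),\qquad\int_0^t\!\!\int_{D(\Omega_s)}R\,|h_s|\,dV_s\,ds\le\frac{C\A(0)}K+o(1).$$

The area of $\Sigma_s$ is bounded uniformly in $s$ and $\rho$. By \eqref{HK}, so is its number of components. Hence the nonnegative quantities $\int_{\Sigma_s}(R-\Ric(\nu,\nu))$ are uniformly bounded, by Lemma \ref{lembubble}(b). For each fixed $s$ they tend to $8\pi$, by the same lemma and Lemma \ref{lemsphere}(b). We also know that $F(s)\to\A(s)$. Integrating Lemma \ref{lemder} and using dominated convergence, we find
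$$|\A(t)-\A(0)+8\pi t|\le C\A(0)/K.$$
Let $K\to\infty$.

\stp{2} \emph{The formula holds for all $t$.}
By \eqref{CY}, $\A(s)\ge c\,a_s(p,1)$, which is bounded below on compact time intervals. So if $\A(0)<\infty$, finitely many applications of Step 1 reach any given time. If $\A(0)=\infty$, then \eqref{balls} applies for all large $r$ and shows that $\A(t)=\infty$.

\stp{3} \emph{In the original time variable, $\A(t)\to\A(X)$ as $t\to0$.}
As $s\to0$, the manifolds $(M,g(s),p)$ converge to $X$, and their volume measures converge to $\mathcal H^3$ by \cite{CC}. By \eqref{CY} there is $\alpha>0$ with $a_s(p,r)\ge\alpha$ for all $r\ge1$ and all small $s$. Let $s\to0$ in \eqref{balls}. For $t\le\frac12\tau(\eta)\alpha$ and all $r\ge1$ we get
$$(1-\eta)\,\mathcal H^3(B_X(p,r))\le\Vol_tB_t(p,r)\le\mathcal H^3(B_X(p,(1+2\eta)r)).$$
Divide by $r$, and let $r\to\infty$, $t\to0$ and $\eta\to0$, in this order. We find that $\A(X)$ is a true limit and that it equals $\lim_{t\to0}\A(t)$.

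\medskip
Steps 2 and 3 give the formula. The bound on $T'$ follows because $\A(t)>0$.
\end{proof}

For smooth initial data with linear volume growth, \eqref{ray} turns the theorem into an identity of Cohn-Vossen type:
$$\lim_{r\to\infty}\frac1r\int_0^t\int_{B_0(p,r)}R\,dV_s\,ds=8\pi t.$$

\section{Proof of the existence theorem}\label{secexist}
\begin{proof}[Proof of Theorem \ref{tmaexist}]
Let $\M$ be Lai's flow from a complete orientable manifold $M$ with $\Ric\ge0$, defined on $[0,T_*)$. Put $\tau=\tau(\frac12)$.

\stp{1} \emph{We have $\M_t=M$ for all $t$, so the flow is complete.}
If $M$ is compact, it is open and closed in $\M_t$. Suppose it is not, and fix $T'<T_*$. The quantity $a_s(p,1)$ is bounded below on $[0,T']$. By \eqref{CY} and \eqref{balls}, there is $\epsilon>0$ such that
$$B_t(p,r)\subset B_s(p,2r)\qquad\text{for all }r\ge1,$$
whenever $\M_s$ is noncompact and $s\le t\le\min\{s+\epsilon,T'\}$. Then $\M_t=\M_s$, and we conclude in finitely many steps.

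\stp{2} \emph{We have $T_*-s\ge\tau\,a_s(x,r)$ for all $x$, $r$ and $s$.}
Otherwise $T_*$ is finite, and Theorem \ref{tmalocal} bounds $\Vol_tB_t(x,r)$ from below on $[s,T_*)$. The Simon--Topping estimate, applied on short time intervals, then bounds the curvature at $x$ up to $T_*$. This contradicts Lai's theorem.

\stp{3} \emph{The theorem holds when $X=(\R^3,g_0)$ is smooth.}
If $\A(X)=\infty$, Step 2 gives $T_*=\infty$. Otherwise Theorem \ref{tmamax} gives $T_*\le\A(X)/8\pi$. Letting $r\to\infty$ in Step 2, we get
$$T_*-s\ge\tau\,(\A(X)-8\pi s).$$
As $s\to T_*$, this yields the opposite inequality.

\stp{4} \emph{The theorem holds in general.}
Let $(M_i,p_i)\to X$ with $\Vol B(p_i,1)\ge v>0$, and let $g_i(t)$ be Lai's flows. Since $X$ is unbounded, \eqref{CY} gives $a_0(p_i,r)\ge cv$ for each fixed $r\ge1$ and large $i$. By Step 2 and \eqref{balls} there is $T_0>0$, depending only on $v$, such that the flows exist on $[0,2T_0]$ and satisfy
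$$\Vol_tB_t(p_i,1)\ge v/2,\qquad B_0(p_i,r)\subset B_t(p_i,r)\subset B_0(p_i,2r).$$
Bishop--Gromov comparison and the Simon--Topping estimate give $|\Rm|\le C(v,r)/t$ on $B_0(p_i,r)$. By Shi's estimates and Hamilton's compactness theorem, a subsequence converges to a flow $(M,g(t))$, $t\in(0,2T_0)$, with $\Ric\ge0$. The inclusions of balls show that every $g(t)$ is complete.

Theorem \ref{tmalocal} also gives, for large $i$,
$$d_{g_i(0)}-\eta r\le d_{g_i(t)}\le d_{g_i(0)}\quad\text{on }B_0(p_i,r),\qquad\text{if }t\le c\,\tau(\eta)\,v.$$
Hence $d_{g(t)}$ converges locally uniformly as $t\to0$, and the limit is isometric to $X$. So $g(t)$ has initial condition $X$, and $M$ is diffeomorphic to $\R^3$.

Finally, continue from $g(T_0)$ by Step 3. The two flows join smoothly, since the equation determines all time derivatives at $T_0$. By Theorem \ref{tmamax}, the resulting flow lasts until
$$T_0+\frac{\A(g(T_0))}{8\pi}=\frac{\A(X)}{8\pi}.$$
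If this time is finite, the curvature becomes unbounded at every point by Lai's theorem.
\end{proof}

\end{document}
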